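\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\def\vp{\varepsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\M{\mathbf{M}}
\def\G{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\T{\mathcal{T}}
\def\Star{\mathrm{Star}}
\def\Bad{\mathrm{Bad}}
\def\Top{\mathrm{Top}}
\def\one{\mathbf{1}}

\title{Classification of geodesic stars and geodesic networks\\ in the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no point of the Brownian sphere is the origin of five disjoint geodesics. This settles the case left open by Miller and Qian and by Le Gall. We then determine all the shapes that the union of the geodesics between two points can take. Up to isomorphism and reversal there are exactly $27$, and they are the networks found by Dauvergne in the directed landscape. The proofs combine a backward exploration of the geodesics to a typical point, which gives a first moment estimate that is sharp up to constants, with a modification of the metric which duplicates exceptional points.
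\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Geodesics in random planar maps}
The Brownian sphere $(S,D,\mu)$ is a random compact geodesic space, equipped with a volume measure and homeomorphic to the $2$-sphere \cite{LGP08}. It is the scaling limit of uniform quadrangulations for the graph distance \cite{LG13,Mie13}, and of triangulations and their duals for first passage percolation distances \cite{CLG19}.

The geodesics towards a typical point form a tree, which was described by Le Gall \cite{LG10}. This tree can be revealed from the outside, by letting the distance to the root decrease and recording the coalescences. In the continuum this is the L\'evy net of Miller and Sheffield \cite{MS21a}. For first passage percolation on Boltzmann maps, Kammerer \cite{Kam24} obtained such a description by running the uniform peeling exploration backwards, and proved that it converges to a coalescing flow. In the present work we use the backward exploration to study the geodesics between \emph{all} pairs of points of the Brownian sphere.

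A point $y$ is a \emph{$k$-star} if there are $k$ non-constant geodesics starting from $y$, called its arms, which are pairwise disjoint apart from $y$. These points were introduced by Miermont in his proof of the uniqueness of the Brownian sphere \cite{Mie13}. Miller and Qian \cite{MQ} proved that there is no $k$-star for $k\ge6$, and that the set of $k$-stars has Hausdorff dimension at most $5-k$ for $k\le5$. Le Gall \cite{LG22} proved that the dimension equals $5-k$ for $k\le4$. Both papers leave open the existence of $5$-stars. The exponent cannot decide this question, because several natural sets of dimension zero are non-empty. An example is the set of points joined to the root by three geodesics.

The \emph{network} from $u$ to $v\neq u$ is the union of all the geodesics from $u$ to $v$. We see it as a directed graph whose vertices are $u$, $v$ and the branching points. Angel, Kolesnik and Miermont \cite{AKM17} studied the normal networks, in which all the geodesics share a segment, and Gwynne \cite{Gw21} extended their results to Liouville quantum gravity (LQG). Miller and Qian \cite{MQ} proved that a network contains at most nine geodesics, and bounded the dimension of the set of pairs of a given type. For the directed landscape, Dauvergne \cite{Dau} obtained a complete list of $27$ networks and discussed the conjectural analogue for the Brownian sphere.

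\subsection{Main results}
\paragraph{Stars.} Our first result decides the critical case.
\begin{theorem}\label{th stars}
Almost surely, the Brownian sphere has no $5$-star.
\end{theorem}
Together with \cite{LG22}, this shows that $k$-stars exist if and only if $k\le4$.

There is a second critical question, which concerns $4$-stars subject to one equation. For $b=(b_1,\dots,b_k)\in S^k$, let $\Star(b)$ be the set of points having $k$ arms which end at $b_1,\dots,b_k$. We also set
$$\Delta_b(y)=D(y,b_1)-D(y,b_2).$$
\begin{theorem}\label{th four}
Almost surely, for all $b\in S^4$, the set $\Delta_b(\Star(b))$ has Lebesgue measure zero.
\end{theorem}

\paragraph{Networks.} Let $\mathbb{G}$ be the set of finite planar directed graphs, with multiple edges allowed, which have exactly one source and one sink and are such that:
\begin{itemize}
\item the source and the sink have degree at most $3$;
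\item the other vertices, called inner vertices, have degree $3$;
\item the inner vertices induce a forest.
\end{itemize}
Up to isomorphism and reversal of all the edges, $\mathbb{G}$ has $27$ elements \cite{Dau}. The degrees of the two ends are $\{1,1\}$, $\{1,2\}$, $\{1,3\}$, $\{2,2\}$, $\{2,3\}$, $\{3,3\}$ for respectively $1$, $1$, $1$, $3$, $6$, $15$ of them.
\begin{theorem}\label{th networks}
Almost surely, the network between any two distinct points of the Brownian sphere belongs to $\mathbb{G}$. Conversely, every element of $\mathbb{G}$ appears as a network in every non-empty open set.
\end{theorem}
Thus the Brownian sphere and the directed landscape have the same networks, although their exponents differ. In particular, even though $4$-stars exist, the four arms of a star never extend to geodesics towards one and the same point.

\subsection{Perspectives}
\paragraph{Other random metrics.} The modification of the metric that we use relies on confluence and on the Weyl scaling of the LQG metric. The exact structure of the Brownian sphere is mostly used to count stars. We therefore expect the method to apply to critical exceptional sets of other planar metrics, provided that a first moment estimate is available up to constants.

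\paragraph{Maps with high degrees.} For the maps of type $a<5/2$ in \cite{Kam24}, a vertex of macroscopic degree is the origin of many geodesics. It would be interesting to compute the star exponents of the other points from the coalescing flow of that paper.

\subsection{Techniques}
Theorems \ref{th stars} and \ref{th four} are proved together. Let us describe the proof of the first one.

We first show that the number of $5$-stars with macroscopic arms has a finite expectation. Five geodesics towards a typical point $x$ stay disjoint down to distance $\vp$ with probability of order $\vp^4$, which balances the volume of a ball. However, the arms of a star close to $x$ need not be geodesics towards $x$, and we cannot afford to lose a factor $\vp^{-o(1)}$. We show that an arm leaves the geodesics towards $x$ at scale $r$ with probability at most a power of $\vp/r$, and we decompose according to the largest scale where this happens.

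We then assume that $5$-stars exist. In this case they are dense. Whenever five disjoint geodesics enter a hull of radius $\vp$, we can change the metric inside the hull so that the arms of \emph{two} small stars are connected to these five geodesics. The exterior of the hull is left unchanged. By the Markov property and scaling, the expected number of macroscopic stars having another one within distance $2\vp$ stays bounded from below as $\vp\to0$. This contradicts the first step.

The idea of excluding a critical set by showing that one point forces many others is classical for Brownian motion, see e.g.\@ Burdzy and Werner \cite{BW96}. Our decomposition over scales is in the spirit of Kesten's separation of arms \cite{Kes87}. Guiding geodesics through thin tubes by a Cameron--Martin shift is a technique of Gwynne and Miller \cite{GM21}. The strong confluence theorem of \cite{MQ} is used throughout.

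\subsection{Plan of the paper}
Section \ref{sec explo} recalls the known results on geodesics and on the backward exploration. Section \ref{sec weyl} explains how we modify the metric. In Section \ref{sec count} we prove the first moment estimate, and in Section \ref{sec twins} we deduce Theorems \ref{th stars} and \ref{th four}. Theorem \ref{th networks} is proved in Section \ref{sec networks}. We end with a conjecture in Section \ref{sec conj}.

\section{The backward exploration of the Brownian sphere}\label{sec explo}
Let $\M$ be the $\sigma$-finite measure such that $\N=\M(dS)\mu(dx)\mu(da_1)$ is the law of the Brownian sphere with its two distinguished points under the It\^o measure of the Brownian snake. Under $\N$, the volume $\sigma=\mu(S)$ has a density proportional to $\sigma^{-3/2}$. By scaling, it is enough to prove our theorems $\M$-a.e. We set
$$\M_k=\M(dS)\,\mu(dx)\,\mu(da_1)\cdots\mu(da_k).$$
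We call $\ell=D(x,\cdot)$ the height. Geodesics to $x$ are parametrized by the height, and other geodesics by length. Events defined by the existence of points or paths are analytic, and all measures are completed. The constants $c,C>0$ may change from line to line.

\subsection{Geodesics}
The following properties hold a.e., simultaneously for all geodesics, by \cite[Section 1]{MQ}.
\begin{itemize}
\item[(G1)] If geodesics $\eta_n$ converge uniformly to a geodesic $\eta:[0,T]\to S$ and if $0<s<t<T$, then $\eta_n$ contains $\eta([s,t])$ for $n$ large enough.
\item[(G2)] The intersection of two geodesics, with their endpoints removed, is connected. In particular, two interior points of a geodesic are joined by a unique geodesic.
\item[(G3)] Two points are joined by finitely many geodesics. An inner vertex of a network has at most two incoming and at most two outgoing edges. The two ends of a network cannot both have degree at least $4$.
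\end{itemize}

\begin{lemma}\label{lem approx}
Let $\eta:[0,T]\to S$ be a geodesic.
\begin{itemize}
\item[(i)] For $t$ small enough, $\eta|_{[0,t]}$ is the only geodesic between its endpoints.
\item[(ii)] If $\eta|_{[s,t]}$ is the only geodesic between its endpoints and $s<s'<t'<t$, then every geodesic with endpoints close enough to $\eta(s)$ and $\eta(t)$ contains $\eta([s',t'])$.
\end{itemize}
Moreover, there is a countable set $\mathcal{C}\subset S$ which meets every non-constant geodesic.
\end{lemma}
\begin{proof}
If (i) failed, there would be infinitely many geodesics from $\eta(0)$ to $\eta(T)$. Point (ii) follows from the Arzel\`a--Ascoli theorem and (G1). For $\mathcal C$, take the points visited at rational times by the geodesics between points of a countable dense set.
\end{proof}

We also use the construction from the Brownian snake, re-rooted at $x$, see \cite{LG10,LG13}.
\begin{itemize}
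\item[(S)] There is a continuous surjection $\mathbf p:[0,\sigma]\to S$, with $\mathbf p(0)=\mathbf p(\sigma)=x$, which maps the Lebesgue measure to $\mu$. Writing $\ell_s=\ell(\mathbf p(s))$, we have $D(\mathbf p(s),\mathbf p(s'))\le \ell_s+\ell_{s'}-2\min_{[s,s']}\ell$. Each time $s$ defines a so-called simple geodesic from $\mathbf p(s)$ to $x$, and every geodesic to $x$ is simple. The simple geodesics of $s$ and $s'$ coincide up to height $\min_{[s,s']}\ell$. The points with several geodesics to $x$ are the images of the skeleton of the Brownian tree. The measure $\mu$ has full support, and $\mu$-almost every point has a unique geodesic to $x$ and is not a $2$-star.
\end{itemize}
We denote by $\gamma_i$ the geodesic from $a_i$ to $x$. Let $\omega$ be the modulus of continuity of $s\mapsto\ell_s$. For $\alpha<1/4$ we have $\omega(v)\le \Xi\,\sigma^{1/4-\alpha}v^\alpha$, where the law of $\Xi$ given $\sigma$ does not depend on $\sigma$ and has all its moments. Integrating over $\sigma$ and taking $\alpha$ close to $1/4$, we get
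\begin{equation}\label{eq holder}
\forall p\ge1,\ \forall v\in(0,1),\qquad \N(\omega(v)\ge1/2)\le C_p\,v^p .
\end{equation}

\subsection{Hulls and slices}
For $y\in S$ and $r<D(y,a_1)$, let $O(y,r)$ be the connected component of $S\setminus\overline B(y,r)$ which contains $a_1$. We write $O_r=O(x,r)$. The hull $H_r=S\setminus O_r$ is a closed Jordan domain, whose boundary carries a length measure of total mass $Z_r$. We equip $\overline{O_r}$ and $H_r$ with their intrinsic metrics. Let $\G_r$ be the $\sigma$-field generated by the pointed measured metric space $\overline{O_r}$, which determines the boundary measure. It increases as $r$ decreases. We set $\P_r=\N(\,\cdot\mid \ell(a_1)>r)$ and we denote by $\Gamma_r$ the set of geodesics from $\partial H_r$ to $x$.

The next two facts come from \cite[Section 4]{MS21a}. See also \cite[Section 2]{MQ}, and \cite{LG19,LG22} for the approach by the Brownian snake.
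\begin{itemize}
\item[(H1)] Under $\P_r$, the variable $Z_r/r^2$ has a density proportional to $z^{-1/2}e^{-3z/2}$. Given $Z_r$, the space $\overline{O_r}$ is a free Brownian disk of perimeter $Z_r$ pointed at $a_1$, and it is independent of $H_r$. The law of $H_r$ is invariant under rotation of the boundary, and $S$ is the gluing of the two pieces. Multiplying distances by $\lambda$ multiplies boundary lengths by $\lambda^2$ and volumes by $\lambda^4$.
\item[(H2)] Given $\G_R$, the hull $H_R$ is obtained by gluing \emph{slices} along geodesics to $x$. The slices are attached to $\partial H_R$ according to a Poisson process of intensity $\mathbf n(\,\cdot\,;\zeta<R)$ per unit length, with one additional independent slice of law $\mathbf n(\,\cdot\mid\zeta=R)$ at a uniform position. Here $\zeta$ is the depth of the slice. A slice contributes a length $Y_t$ to $\partial H_{R-t}$. Under $\mathbf n$, the process $Y$ is an excursion with duration $\zeta$ of a continuous-state branching process, and
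$$\mathbf n\big(1-e^{-\lambda Y_t}\big)=\tfrac32\Big(t+\sqrt{3/(2\lambda)}\Big)^{-2}.$$
The region between two geodesics of $\Gamma_R$, cut open along them, is the gluing of the slices between them. The two geodesics are distinct at height $s$ if and only if each of the two regions contains a slice of depth larger than $R-s$.
\end{itemize}
The third fact is part of the construction of the Brownian disk in \cite{BM17}, see also \cite{LG19}.
\begin{itemize}
\item[(H3)] In a free Brownian disk of perimeter $z$ pointed at $a$, the boundary can be parametrized by a circle of length $z$ so that the distance to $a$ is, up to an additive constant, $\sqrt3$ times a Brownian bridge. There is an independent Poisson process of atoms on the circle, each with a depth, and those of depth larger than $w$ have intensity $3/w^2$. If an arc from $b$ to $b'$ contains no atom of depth larger than $w$, then $b$ and $b'$ have geodesics to $a$ which coincide at all distances from $a$ up to $d(a,\partial)-w$.
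\end{itemize}

\subsection{Estimates for the perimeter process}
For $s\le R$, we set
$$\cN(s,R)=\#\{\gamma(s);\ \gamma\in\Gamma_R\}\qquad\text{and}\qquad V_s=\exp(Z_s/s^2).$$
Assume that $s\le R/2$ and write $t=R-s$. By (H2), given $\G_R$, the variable $\cN(s,R)-1$ is Poisson with mean $\beta Z_R$, where
\begin{equation}\label{eq beta}
3s/R^3\le\beta=\tfrac32(t^{-2}-R^{-2})\le 9s/R^3 .
\end{equation}
Moreover $Z_s=X_0+\dots+X_{\cN(s,R)-1}$, where $X_0$ comes from the slice of depth $R$. The $X_i$'s are independent, they are identically distributed for $i\ge1$, and their laws do not depend on $Z_R$.

\begin{lemma}\label{lem perimeter}
Let $s\le R/2$.
\begin{itemize}
\item[(i)] The variables $X_i/s^2$ have densities bounded by $C(y^{-1/2}+y^{1/2})e^{-3y/2}$.
\item[(ii)] For $0\le i\le4$, we have $\E[V_s\one_{\cN(s,R)>i}\mid\G_R]\le C(sZ_R/R^3)^i\,V_R^{7s/R}$.
\item[(iii)] For every event $E$ determined by $H_s$, we have $\P(E\mid\G_R)\le CV_R^{1/8}\,\P_R(E)^{1/16}$.
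\end{itemize}
\end{lemma}
\begin{proof}
With $\lambda'=2\lambda t^2/3$, we have
$$\mathbf n(e^{-\lambda Y_t};Y_t>0)=\frac3{2t^2}\Big(\frac2{1+\sqrt{\lambda'}}-\frac1{(1+\sqrt{\lambda'})^2}\Big).$$
The function $1/(1+\sqrt\lambda)$ is the Laplace transform of the non-negative function $(\pi y)^{-1/2}-e^y\mathrm{erfc}(\sqrt y)$. Hence $Y_t$ has a density bounded by $Ct^{-3}y^{-1/2}$ on $(0,\infty)$. By the Markov property, the densities of $X_1$ and $X_0$ are obtained by multiplying it by $\beta^{-1}e^{-3y/(2s^2)}$ and by $y(R/s)^3e^{-3y/(2s^2)}$ respectively. This proves (i), which gives $\E[e^{X_0/s^2}]\le C$. By concavity we also have
$$\E[e^{X_1/s^2}]=\frac{t^{-2}-(t+\sqrt3s)^{-2}}{t^{-2}-(t+s)^{-2}}\le\sqrt3 .$$
So the expectation in (ii) is at most $C(\beta Z_R)^ie^{(\sqrt3-1)\beta Z_R}$, and we conclude by \eqref{eq beta}.

For (iii), take $R=1$. By (H1), we can write $\P(E\mid Z_1=z)$ as the expectation of a $[0,1]$-valued function of a Poisson variable of mean $\beta z$, and this function does not depend on $z$. The Cauchy--Schwarz inequality gives
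$$\P(E\mid Z_1=z)^2\le e^{\beta(z-z')^2/z'}\,\P(E\mid Z_1=z').$$
Averaging over $z'\in[z+1,z+2]$, we get $\P(E\mid Z_1=z)^2\le Ce^{2z}\P_1(E)$. It remains to take the power $1/16$, and to use that $p\le p^{1/8}$ for $p\in[0,1]$.
\end{proof}

From now on $k\in\{4,5\}$. We record two consequences of the lemma. If $E$ is determined by $H_{R/2}$ and $s\le R/64$, then by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq rare}
\E[\one_EV_s^{1/2}\mid\G_R]\le CV_R^{1/8}\,\P_R(E)^{1/32}.
\end{equation}
Furthermore, for all $s\le R$,
\begin{equation}\label{eq arms}
\E[V_s^{1/8}\one_{\cN(s,R)\ge k}\mid\G_{4R}]\le C(s/R)^{k-1}V_{4R}^{1/2}.
\end{equation}
Indeed, (ii) and Jensen's inequality give $\E[V_s^{1/8}\mid\G_{4R}]\le CV_{4R}^{1/2}$ for all $s\le R$, which is enough when $s>R/64$. When $s\le R/64$, we first condition on $\G_R$, and (ii) gives the bound $C(s/R)^{k-1}V_R^{1/8}$.

\section{Modifying the metric}\label{sec weyl}
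\subsection{Weyl scaling}
We use the identification of the Brownian sphere with the $\sqrt{8/3}$-LQG sphere \cite{MS21b,GM21}, and the description of the latter by the Liouville field with three insertions \cite{AHS17,AHS24}. This field is a Gaussian free field plus a deterministic function and an independent constant, whose distribution is equivalent to the Lebesgue measure. We need the following consequence, where $\gamma=\sqrt{8/3}$ and $\xi=\gamma/4$.
\begin{itemize}
\item[(Q)] There is a $\sigma$-finite measure on fields $\phi$, with an associated metric $D_\phi$ and measure $\mu_\phi$, such that the law of $(\C\cup\{\infty\},D_\phi,\mu_\phi,\infty)$ has the same null sets as $\M(dS)\mu(da_1)$. The metric induces the usual topology, and the intrinsic metric of an open set is determined by the field in this set. Almost everywhere, for all continuous $f$ with compact support, $D_{\phi+f}$ is obtained by weighting $D_\phi$-lengths by $e^{\xi f}$, and $\mu_{\phi+f}=e^{\gamma f}\mu_\phi$. If $f$ is moreover Lipschitz, then $\phi\mapsto\phi+f$ preserves null sets. In a disc away from the three insertions, which are typical points, $\phi$ modulo constants has the same null sets as the whole-plane Gaussian free field.
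\end{itemize}
Let $\mathcal F$ be the countable family of compactly supported functions which are piecewise linear on a dyadic triangular grid, with rational values at the nodes. By (Q), we have the following \emph{transfer principle}. If a property holds $\M_k$-a.e., then a.e.\@ it holds for all the spaces $(D_{\phi+f},\mu_{\phi+f})$, $f\in\mathcal F$, with the same marked points $x$, $a_1=\infty$, $a_2,\dots,a_k$.

\begin{lemma}\label{lem 01}
Consider a property of open sets $U$ which is increasing in $U$ and depends only on the intrinsic metric of $U$ up to a multiplicative constant. If it holds with positive measure for some disc away from the insertions, then a.e.\@ it holds for every non-empty open set.
\end{lemma}
\begin{proof}
For the whole-plane field, the probability of the property is the same for all discs, by translation and scale covariance of the metric \cite{GM21}. By monotonicity, it equals the probability that the property holds for all discs with a given centre. This is a germ event, so it has probability $0$ or $1$. We conclude by (Q).
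\end{proof}

\begin{lemma}\label{lem generic}
Fix a disc $U$, points $z_j,z'_j\in\C$ for $1\le j\le n$, and signs, and let $\Theta(\phi)=\sum_j\pm D_\phi(z_j,z'_j)$. Let $\Lambda(\phi)\subset\R$ be a Lebesgue-null set which is unchanged when a function vanishing outside $U$ is added to $\phi$. Then the following event is null: $\Theta\in\Lambda$, some geodesic from $z_1$ to $z'_1$ meets $U$, and for each $j\ge2$ some geodesic from $z_j$ to $z'_j$ avoids $U$.
\end{lemma}
\begin{proof}
Let $g$ be smooth, positive on $U$ and zero elsewhere. The functions $s\mapsto D_{\phi+sg}(z_j,z_j')$ are locally Lipschitz. If $\phi+sg$ belongs to the event and if these functions are differentiable at $s$, then the first one has a positive derivative and the others have derivative zero. But the derivative of a Lipschitz function vanishes almost everywhere on the preimage of a null set. Hence the set of $s$ such that $\phi+sg$ belongs to the event is Lebesgue-null. Fubini's theorem and (Q) end the proof.
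\end{proof}

\subsection{Wiring a graph into the sphere}\label{sec wiring}
Fix a realization of $\phi$ and write $D=D_\phi$. Let $F$ be a closed neighbourhood of $\infty$, and let $\mathsf G$ be a finite graph embedded in $S$ which meets $F$ only at vertices. Some of its edges, called \emph{rigid}, are $D$-geodesics and are given their $D$-length. The other edges, called \emph{free}, are given arbitrary positive lengths. We now construct metrics whose geodesics follow the shortest paths of $F\cup\mathsf G$.

Let $\rho>0$ be small. Let $K_0$ be the union of $F$, the rigid edges and the closed $D$-balls of radius $\rho$ around the vertices. Each free edge contains an arc which joins the balls of its endpoints and is otherwise disjoint from $K_0$. We replace it by a nearby simple arc of finite $D$-length with the same property, obtained by concatenating short geodesics and erasing loops. These arcs can be taken pairwise disjoint. Let $K$ be their union with $K_0$.

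Choose a continuous function $w:S\to(0,\infty)$, equal to $1$ near $K_0$, such that the integral of $w$ along each arc is the prescribed length of the free edge. Let $D_K$ be the distance obtained by minimizing $\int w\,ds$ over paths in $K$, where $ds$ is the $D$-length. We call the minimizers $K$-geodesics. A $K$-geodesic spends a length at most $2\rho$ between its first and last visits to each ball. So the balls change the lengths of shortest paths by $O(\rho)$ only.

\begin{lemma}\label{lem wiring}
There exist $f_n\in\mathcal F$ such that the metrics $D_n=D_{\phi+f_n}$ satisfy the following properties.
\begin{itemize}
\item[(i)] We have $f_n=0$ near $K_0$. For $n$ large, $f_n\ge0$ outside any given neighbourhood of the support of $w-1$.
\item[(ii)] Assume that $D_K(u,v)<\infty$ and $D_n(u_n,u)+D_n(v_n,v)\to0$. Then $D_n(u_n,v_n)\to D_K(u,v)$. Moreover, any sequence of $D_n$-geodesics from $u_n$ to $v_n$, parametrized by $D$-length, has a subsequence which converges uniformly to a $K$-geodesic.
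\item[(iii)] Assume that this limit contains a segment of a rigid edge, or of two aligned rigid edges, within distance $\rho/3$ of a vertex. Then, along the subsequence, the $D_n$-geodesics eventually contain any given compact part of the interior of this segment.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\widetilde w_n=w\cdot(1+n(D(\cdot,K)-1/n)_+)$. We obtain $f_n$ by interpolating $\xi^{-1}\log\widetilde w_n$ on a fine enough grid, after rounding the values at the nodes towards zero to a multiple of $1/n$. Then (i) holds. The weights $e^{\xi f_n}$ are at least $(1-o(1))w$, converge to $w$ uniformly on $K$, and tend to infinity locally uniformly outside $K$.

Using a $K$-geodesic as a competitor, we get $\limsup D_n(u_n,v_n)\le D_K(u,v)$. The $D_n$-geodesics thus have bounded $D$-lengths, so that they have subsequential limits, and these limits lie in $K$. The lower semicontinuity of $\int w\,ds$ proves (ii). Finally, a piece of $D_n$-geodesic which stays within distance $\rho/2$ of a vertex is a $D$-geodesic, because $f_n=0$ on the ball of radius $\rho$. So (iii) follows from (G1).
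\end{proof}

\section{The number of stars}\label{sec count}
Fix $L>0$ and write $a=(a_1,\dots,a_k)$. When $k=5$, we set
$$\Sigma=\{y\in\Star(a);\ a_1,\dots,a_k\in O(y,2)\text{ and }\mu(O(y,1/2))\le L\},$$
and $\overline\M=\M(dS)\mu^{\otimes k}(da)$. When $k=4$, we add the condition $\Delta_a(y)=\theta$ to the definition of $\Sigma$, and we set $\overline\M=\M(dS)\mu^{\otimes k}(da)\,d\theta$, where $\theta\in\R$. This section is devoted to the following estimate.
\begin{proposition}\label{prop finite}
We have $\int\#\Sigma\,d\overline\M<\infty$.
\end{proposition}

\subsection{Geodesics to a nearby point}
Let $\vp\le r/100$. We define two events which control the geodesics ending in $\overline B(x,\vp)$.

Let $\Top(r,\vp)$ be the event that some geodesic from $\partial H_r$ to $\partial H_{r/8}$, of length at most $7r/8+2\vp$, contains none of the points $\gamma(r/4)$ for $\gamma\in\Gamma_r$. All the paths with such endpoints and such a length stay in $H_{2r}\setminus H_{r/16}$. So this event belongs to $\G_{r/16}$ and is determined by $H_{2r}$. As $\vp\to0$, any limit of such geodesics is a part of an element of $\Gamma_r$. By (G1) and scaling,
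\begin{equation}\label{eq top}
\P_{4r}(\Top(r,\vp))\longrightarrow0\qquad\text{as }\vp/r\to0 .
\end{equation}

Let $d$ be the intrinsic metric of $\overline{O_{r/2}}$. Let $\Bad(r,\vp)$ be the event that there exist $\gamma\in\Gamma_{4r}$ and $b\in\partial H_{r/2}$ such that
$$d(\gamma(2r),b)\le 3r/2+2\vp\qquad\text{and}\qquad d(\gamma(2r),b)<r+d(\gamma(r),b).$$
This event belongs to $\G_{r/2}$ and is determined by $H_{4r}$.

\begin{lemma}\label{lem follow}
Assume that $\Bad(r,\vp)$ does not occur, and let $\gamma\in\Gamma_{4r}$. If a geodesic $\eta$ starts in $\overline B(x,\vp)$ and has $\gamma(2r)$ as an interior point, then it goes through $\gamma(r)$.
\end{lemma}
\begin{proof}
Let $b$ be the last point of $\partial H_{r/2}$ on $\eta$ before $\gamma(2r)$. Then
$$d(\gamma(2r),b)=D(\gamma(2r),b)\le(2r+\vp)-(r/2-\vp).$$
Therefore $D(\gamma(2r),b)\ge r+D(\gamma(r),b)$, so that $\gamma(r)$ lies on a geodesic from $b$ to $\gamma(2r)$. This geodesic is unique by (G2).
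\end{proof}

\begin{lemma}\label{lem bad}
We have $\P_{8r}(\Bad(r,\vp))\le C(\vp/r)^{1/8}$.
\end{lemma}
\begin{proof}
By scaling, take $r=1$. Consider a point $a$ with $\ell(a)>2$ which has a unique geodesic $\gamma_a$ to $x$. Let $d$ be the intrinsic metric of the component of $S\setminus\overline B(x,1/2)$ containing $a$. We say that $a$ is \emph{unstable} if some boundary point $b$ of this component satisfies
$$d(a,b)\le\ell(a)-1/2+2\vp\qquad\text{and}\qquad d(a,b)<d(a,\gamma_a(1))+d(\gamma_a(1),b).$$

We first bound the probability that $a_1$ is unstable given $Z_{1/2}=z$, using (H1) and (H3). The bridge reaches its minimum at $b_0=\gamma_1(1/2)$, and its value at $b$ exceeds the minimum by at most $2\vp$. The geodesic from $b_0$ to $a_1$ is unique and goes through $\gamma_1(1)$. Hence both arcs between $b_0$ and $b$ contain an atom of depth larger than $1/2$.

Let $u=\vp^{2/3}$. There is such an atom within distance $u$ of $b_0$ on the circle with probability at most $24u$. Otherwise $z>2u$, and the Brownian excursion obtained by re-rooting the bridge at $b_0$ goes below $2\vp$ on $[u,z-u]$. Each half of this excursion has a density at most $2^{3/2}$ with respect to a three-dimensional Bessel process. The latter goes below $2\vp$ after time $u$ with probability at most $C\vp/\sqrt u$. So, if $\mathcal U$ is the set of unstable points,
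$$\N[\mu(\mathcal U)/\sigma]=\N(a_1\in\mathcal U)\le C\vp^{2/3}.$$

Now assume that $\Bad(1,\vp)$ occurs with $\gamma$ and $b$. By the triangle inequality, every point of height larger than $2$ whose unique geodesic to $x$ goes through $\gamma(2)$ is unstable. By (S), $\gamma$ is the simple geodesic of a time $s$ with $\ell_s=4$. If $\omega(v)<1/2$, then the simple geodesics of all the times in $[s,s+v]$ go through $\gamma(2)$, so that $\mu(\mathcal U)\ge v$. Therefore
$$\N(\Bad(1,\vp))\le\N(\omega(v)\ge1/2)+\N(\sigma>1/v)+Cv^{-2}\vp^{2/3}.$$
We take $v=\vp^{1/4}$ and use \eqref{eq holder}.
\end{proof}

\subsection{Induction over the scales}
We set $r_j=2^j\vp$. We abbreviate $\G_{r_j}$, $V_{r_j}$, $\Bad(r_j,\vp)$, $\Top(r_j,\vp)$ to $\G_{(j)}$, $V_{(j)}$, $\Bad_j$, $\Top_j$. Let $12\le j\le m-3$. Applying \eqref{eq rare} with $R=r_{j+3}$, Lemma \ref{lem bad}, and then \eqref{eq arms}, we obtain
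\begin{equation}\label{eq one scale}
\E\big[\one_{\Bad_j}\one_{\cN(r_{j+3},r_m)\ge k}\,V_{(j-8)}^{1/2}\ \big|\ \G_{(m+2)}\big]\le C2^{-cj}\,2^{-(k-1)(m-j)}\,V_{(m+2)}^{1/2}.
\end{equation}

Let $A_m$ be the event that some point of $\overline B(x,\vp)$ has $k$ arms ending on $\partial H_{r_m}$. For $m\ge2$, it is determined by $H_{r_{m+1}}$. Since small balls around a star could have an atypical volume, we introduce the weight
$$W=\vp^4\Big/\inf_{y\in\overline B(x,\vp)}\mu(B(y,\vp)),$$
which is determined by $H_{4\vp}$. By (S) and \eqref{eq holder}, the tail of $W$ under $\P_{4\vp}$ decays faster than any power. Lemma \ref{lem perimeter}(iii) then gives, for $j\ge3$,
\begin{equation}\label{eq W}
\E[W\mid\G_{(j)}]\le C_jV_{(j)}^{1/8}.
\end{equation}

\begin{lemma}\label{lem induction}
For all $m\ge2$, we have $\E[W\one_{A_m}\mid\G_{(m+2)}]\le C\,2^{-(k-1)m}\,V_{(m+2)}^{1/2}$.
\end{lemma}
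\begin{proof}
Let $q_m$ be the best constant in this inequality. It is finite by \eqref{eq W} and does not depend on $\vp$ by scaling. Fix $J\ge12$ and let $m\ge J+3$.

On $A_m\setminus\Top_m$, each of the $k$ arms goes through $\gamma(r_{m-2})$ for some $\gamma\in\Gamma_{r_m}$. Let $j$ be the largest integer in $[J,m-3]$ such that $\Bad_j$ occurs. By Lemma \ref{lem follow}, each arm also goes through the corresponding point $\gamma(r_{j+1})$. Since the arms are disjoint, we get $\cN(r_{j+3},r_m)\ge\cN(r_{j+1},r_m)\ge k$. If there is no such $j$, then $\cN(r_J,r_m)\ge k$ for the same reason. As $A_m\subset A_i$ for $i\le m$, this shows that
$$\one_{A_m}\le\one_{\Top_m}\one_{A_{m-10}}+\sum_{j=J}^{m-3}\one_{\Bad_j}\one_{\cN(r_{j+3},r_m)\ge k}\one_{A_{j-10}}+\one_{\cN(r_J,r_m)\ge k}.$$
We multiply by $W$ and take conditional expectations. In the first term we condition on $\G_{(m-8)}$ and use \eqref{eq rare} and \eqref{eq top}. In the term of index $j$ we condition on $\G_{(j-8)}$ and use \eqref{eq one scale}. In the last term we use \eqref{eq W} and \eqref{eq arms}. We get
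$$q_m\le C_J+(\delta_m+C2^{-cJ})\max_{2\le i\le m-10}q_i,$$
where $\delta_m\to0$ and $C$ does not depend on $J$. Taking $J$ large enough, we conclude that $(q_m)$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop finite}]
Take $\vp=2^{-m}/4$, so that $r_m=1/4$. For every $y\in S$ we have $\int_{B(y,\vp)}W\,\mu(dx)\ge\vp^4$. Applying this to finite subsets of $\Sigma$, we see that
$$\#\Sigma\le\liminf_{m\to\infty}\ \vp^{-4}\int W\,\one_{D(x,\Sigma)<\vp}\,\mu(dx).$$
If $y\in\Sigma$ and $D(x,y)<\vp$, then $O(y,2)\subset O_1\subset O(y,1/2)$. So $A_m$ occurs, and $a_2,\dots,a_k$ lie in the set $O_1$, which has volume at most $L$. When $k=4$, we also have $|\theta-\Delta_a(x)|\le2\vp$. By Fatou's lemma and Lemma \ref{lem induction},
$$\int\#\Sigma\,d\overline\M\le \liminf_{m\to\infty}\ C L^{k-1}\,\vp^{-4}\,\vp^{5-k}\,\vp^{k-1}\,\N\big[V_1^{1/2};\ell(a_1)>1\big].$$
The powers of $\vp$ cancel, and the last integral is finite by (H1).
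\end{proof}

\section{Twin stars}\label{sec twins}
\subsection{Seeds}
A \emph{$5$-seed} is a point with five arms. A \emph{$4$-seed} is a point $y$ with four arms $\eta_1,\dots,\eta_4$ such that, for all $t$ small enough and all $\delta>0$, zero is a Lebesgue density point of
$$\Delta_g\big(\Star(g)\cap B(y,\delta)\big),\qquad\text{where }g=(\eta_i(t))_{1\le i\le4}.$$

\begin{lemma}\label{lem seed}
If $\Delta_b(\Star(b))$ has positive measure for some $b\in S^4$, then there is a $4$-seed.
\end{lemma}
\begin{proof}
Consider the space of quadruples of arms ending at $b$, with the uniform topology. We map a quadruple with origin $y$ to $\Delta_b(y)$. For each set in a countable basis, almost every point of its image is a density point of this image. So there is a quadruple $(\eta_i)$, with origin $y$, such that $\Delta_b(y)$ is a density point of the image of each of its neighbourhoods. By (G1), the quadruples close to it go through the points $g_i=\eta_i(t)$. Their origins $y'$ then belong to $\Star(g)$ and satisfy $\Delta_g(y')=\Delta_b(y')-\Delta_b(y)$.
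\end{proof}

Theorems \ref{th stars} and \ref{th four} thus follow if a.e.\@ there is no $k$-seed. \textbf{In the rest of this section, we assume by contradiction that $k$-seeds exist with positive measure.}

When $k=4$, the arms $1$ and $2$ are either adjacent or opposite, and we fix one of these two types which occurs with positive measure. The insertions are not stars by (S). So Lemma \ref{lem 01} shows that a.e.\@ the seeds of this type are dense. By relabelling the arms, using only the exchanges $1\leftrightarrow2$ and $3\leftrightarrow4$ when $k=4$, we can give a seed any cyclic order of its type.

We work under $\M_k$. For $s\le1/4$, let $G(s)$ be the event that:
\begin{itemize}
\item $a_1,\dots,a_k\in O_3$ and $\mu(O_{1/4})\le L$;
\item the points $\gamma_1(s),\dots,\gamma_k(s)$ are distinct and, when $k=4$, their cyclic order has the chosen type.
\end{itemize}
From now on we include the points $a_2,\dots,a_k$ in $\G_s$. This does not affect the conditional law of $H_s$, and $G(s)\in\G_s$.

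The event $G(1/4)$ has finite measure. It has positive measure for $L$ large enough, which we now assume. Indeed, $\cN(1/4,4)\ge k$ has positive probability, and by (S), for each $\gamma\in\Gamma_4$, a set of points of positive volume have their geodesic to $x$ going through $\gamma(7/2)$. By (H2) and \eqref{eq beta},
\begin{equation}\label{eq lower}
\forall \vp\le1/8,\qquad\M_k(G(\vp))\ge c_0\,\vp^{k-1}
\end{equation}
for some $c_0>0$.

Let $J\ge12$, assume that $r_{J+2}\le1/8$, and set $b=(\gamma_i(r_J))_{1\le i\le k}$. On $G(\vp)$ we define $\mathcal Y=\Star(b)\cap B(x,\vp)$ and
$$X=\begin{cases}\one_{\#\mathcal Y\ge2}&\text{if }k=5,\\ \vp^{-1}\,\mathrm{Leb}\{\theta;\ \Delta_b=\theta\text{ at two distinct points of }\mathcal Y\}&\text{if }k=4.\end{cases}$$
Then $X\le4$, and $X$ is a scale-invariant function of the hull $H_{r_{J+2}}$ marked with the points $\gamma_i(r_{J+2})$.

\subsection{Creating twins inside a hull}
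\begin{lemma}\label{lem twins}
We have $\E[X\mid\G_\vp]>0$ a.e.\@ on $G(\vp)$.
\end{lemma}
\begin{proof}
The event $\{\E[X\mid\G_\vp]=0,\ X>0\}$ is null. By the transfer principle, it suffices to find, for a.e.\@ realization in $G(\vp)$, a function $f\in\mathcal F$ which leaves the marked space $\overline{O_\vp}$ unchanged and for which $X>0$.

\medskip\noindent\emph{Step 1: the graph.} Choose $t<t'<\vp$ such that the $\gamma_i(t')$ are distinct and no two geodesics of $\Gamma_\vp$ merge at a height in $[t,t']$. Then $\T=\bigcup_{\gamma\in\Gamma_\vp}\gamma([0,t'])$ is a finite tree in $H_{t'}$, with $\cN(t',\vp)$ leaves on $\partial H_{t'}$. Since the geodesic from $b_i$ to $x$ is unique, there is $s>0$ such that
\begin{equation}\label{eq slack}
D(z,b_i)\ge r_J-t'+s\qquad\text{for all $i$ and all such leaves $z\neq\gamma_i(t')$.}
\end{equation}
Fix $\kappa>0$ with $10\kappa<\min(s,t'-t)$.

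If we collapse the part of $\T$ below height $t$, then $H_{t'}$ becomes homeomorphic to the Euclidean disc of radius $2$, and $\T$ becomes a union of radii. We choose the homeomorphism so that the points of $\T$ at height $t+\kappa u$ have modulus $u$ for $u\in[0,1]$, and so that the points $\gamma_i(t+\kappa)$ become the vertices $p_i$ of a regular polygon.

Choose two points $y_1,y_2$ inside this polygon, which are not on the lines containing the radii and are not aligned with any $p_i$. When $k=4$, we also require that
\begin{equation}\label{eq hyperbola}
|y_1-p_1|-|y_1-p_2|=|y_2-p_1|-|y_2-p_2|,
\end{equation}
by taking two generic points on a hyperbola with foci $p_1$ and $p_2$. Draw the $2k$ segments $[y_j,p_i]$, put a vertex at each crossing, and give each piece $\kappa$ times its Euclidean length. On the radii, this is the $D$-length.

We transport this drawing back to $H_{t'}$. Since seeds are dense and have every allowed cyclic order, we can deform it near $y_1$ and $y_2$ so that these points are seeds and $[y_j,p_i]$ starts with a short initial part of the arm $i$ of $y_j$. We take these parts short enough for Lemma \ref{lem approx}(i) to apply. They are declared rigid, as are the edges of $\T$. The other edges are free, and the total lengths of the pieces are unchanged. We apply the construction of Subsection \ref{sec wiring} to this graph, with $F=\overline{O_{t'}}$.

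\medskip\noindent\emph{Step 2: the $K$-geodesics.} For $\rho$ small enough, the following two properties hold.
\begin{itemize}
\item[(a)] The $K$-geodesics from $x$ to points of $\partial H_\vp$ stay in $K_0$.
\item[(b)] Up to its pieces in the balls, a $K$-geodesic from $y_j$ to $b_i$ follows $[y_j,p_i]$ and then $\gamma_i$.
\end{itemize}
For (a), consider the function equal to $\ell$ on $\T\cup F$ and to $t+\kappa|\cdot|$ on the segments. It is $1$-Lipschitz along paths. On each edge of a segment its increment is strictly smaller than the length, since no segment is radial. So a path using such an edge is longer than $\vp$, whereas the geodesics of $\Gamma_\vp$ lie in $\T\cup F$.

For (b), the announced route has length $\kappa|y_j-p_i|+r_J-t-\kappa$. Any route leaves the unit disc of the drawing for the last time along some radius. If this is not the radius through $p_i$, then its remaining length is at least $r_J-t-\kappa+s$ by \eqref{eq slack}, which is too large. Otherwise the route goes through $p_i$, and the straight segment is the unique shortest way to get there.

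These comparisons involve finitely many strict inequalities, so they are not affected by errors of order $\rho$. When $k=4$, by \eqref{eq hyperbola} the two numbers $D_K(y_j,b_1)-D_K(y_j,b_2)$ differ by $O(\rho)$. We make them equal by adding $O(\rho)$ to the length of a free edge of $[y_2,p_1]$ or of $[y_2,p_2]$. This preserves (a) and (b).

\medskip\noindent\emph{Step 3: the exterior is unchanged.} Let $D_n$ be given by Lemma \ref{lem wiring}. By (a) and the compactness of $\partial H_\vp$, for $n$ large all the $D_n$-geodesics from $x$ to points of $\partial H_\vp$ stay in $\{f_n\ge0\}$. Hence $D_n(x,\cdot)\ge\vp$ on $\partial H_\vp$. Equality holds because $f_n=0$ on the geodesics of $\Gamma_\vp$. Since $f_n=0$ on $F$, the set $O_\vp$, its intrinsic metric and its measure are the same for $D_n$ and for $D$. So are the points $b_i$.

\medskip\noindent\emph{Step 4: the twins.} Fix $j$, let $\eta_i$ be the arms of $y_j$, and set $g_i=\eta_i(\rho/4)$. By (b) and the uniqueness of the initial parts of the arms, the $K$-geodesics from $y_j$ to $b_i$ start with $\eta_i([0,\rho])$. For distinct values of $i$ they are disjoint apart from $y_j$.

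Applying Lemma \ref{lem wiring}(ii) and (iii) to sequences of points which tend to $y_j$, we find $\delta>0$ and $n_0$ with the following property. For all $n\ge n_0$ and $y\in B(y_j,\delta)$, every $D_n$-geodesic from $y$ to $b_i$ starts with a $D$-geodesic from $y$ to $g_i$. Moreover, its part after $g_i$ is disjoint from the $D_n$-geodesics from $y$ to the other points $b_{i'}$.

Hence each $y\in\Star(g)\cap B(y_j,\delta)$ belongs to $\Star(b)$ for $D_n$. It also satisfies $D_n(x,y)<\vp$ if $\delta$ is small and $n$ is large, because $D_K(x,y_j)<t'$. This gives $X=1$ when $k=5$.

When $k=4$, let $\Delta^n_b$ be the function $\Delta_b$ for the metric $D_n$. For $y$ as above, we have $\Delta^n_b(y)=\Delta_g(y)+\Delta_b^n(y_j)$. Thus $\Delta_b^n$ takes on $\mathcal Y\cap B(y_j,\delta)$ all the values in $I_j+\Delta^n_b(y_j)$, where $I_j$ does not depend on $n$ and has zero as a density point. The set $I_1\cap I_2$ has positive measure, and $\Delta^n_b(y_1)-\Delta_b^n(y_2)\to0$ by Step 2. By continuity of translations in $\mathrm L^1$, we get $X>0$ for $n$ large.
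\end{proof}

\subsection{Proof of Theorems \ref{th stars} and \ref{th four}}
Take $\vp=2^{-m}/4$ with $m\to\infty$, so that $r_m=1/4$.

\medskip\noindent\emph{Step 1: extending the arms.} Let $\Top'$ be the event that, for some $i$, a geodesic from $a_i$ to a point of $\partial H_{1/32}$, of length at most $\ell(a_i)-1/32+2\vp$, avoids $\gamma_i(1/16)$. It belongs to $\G_{1/64}$. It decreases to a null event as $\vp\to0$, by (G1) and the uniqueness of $\gamma_i$. By \eqref{eq beta}, the conditional probability of $G(\vp)$ given $\G_{1/64}$ is at most $C(\vp Z_{1/64})^{k-1}$. By dominated convergence, $\M_k(G(\vp)\cap\Top')=o(\vp^{k-1})$.

Next, let $12\le j\le m-3$. On $G(\vp)$ we have $\cN(r_{j+3},r_m)\ge k$ and $\cN(\vp,r_{j-8})\ge k$. The latter event has conditional probability at most $C2^{-(k-1)j}V_{(j-8)}^{1/2}$ given $\G_{(j-8)}$. So \eqref{eq one scale} gives $\M_k(G(\vp)\cap\Bad_j)\le C2^{-cj}\vp^{k-1}$. In view of \eqref{eq lower}, we can fix $J$ such that, for all large $m$, the event
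$$G'=G(\vp)\setminus\Big(\Top'\cup\bigcup_{j=J}^{m-3}\Bad_j\Big)\in\G_\vp\qquad\text{satisfies}\qquad\M_k(G')\ge \frac{c_0}2\,\vp^{k-1}.$$

On $G'$, by Lemma \ref{lem follow}, every geodesic from a point $y\in B(x,\vp)$ to $a_i$ goes through $b_i=\gamma_i(r_J)$. In particular $\Delta_a-\Delta_b$ is constant on $B(x,\vp)$. If $y\in\mathcal Y$, then its arm towards $b_i$, followed by $\gamma_i$, is a geodesic to $a_i$. These geodesics are still disjoint apart from $y$. Indeed, if the arm towards $b_i$ met $\gamma_{i'}$ above $b_{i'}$, we would get a geodesic from $y$ to $a_{i'}$ avoiding $b_{i'}$. Since $O_3\subset O(y,2)$ and $O(y,1/2)\subset O_{1/4}$, we conclude that $y\in\Sigma$, provided that $\theta=\Delta_a(y)$ when $k=4$.

\medskip\noindent\emph{Step 2: uniformity in $\vp$.} For $M\ge1$, set $X_M=X\one_{\mu(B(x,2\vp))\le M\vp^4}$ and $\Pi_M=\E[X_M\mid\G_\vp]$. Then $\Pi_M$ increases to $\Pi=\E[X\mid\G_\vp]$.

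Let $R=r_{J+2}$, and let $R^2\mathbf z$ be the vector of the lengths of the $k$ arcs of $\partial H_R$ between the points $\gamma_i(R)$. By (H1), given $\G_R$, the law of the marked hull $H_R$ rescaled by $1/R$ depends only on $\mathbf z$ and on the cyclic order of the marks. There are finitely many orders, and we omit them from the notation. Moreover $\G_\vp$ is generated by $\G_R$ and by the marked annulus $H_R\setminus H_\vp$. Since $R/\vp$ is fixed, it follows that
$$\P\big(\Pi>0,\ \Pi_M<1/M\mid\G_R\big)=\psi_M(\mathbf z),$$
where the function $\psi_M$ does not depend on $\vp$ and decreases pointwise to zero as $M\to\infty$.

By \eqref{eq beta}, the event $G(R)\cap\{\cN(R,1/4)>k\}$ has measure $O(R^k)$, and the event $G(R)\cap\{\cN(R,1/4)=k\}$ has measure $O(R^{k-1})$. On the latter, the coordinates of $\mathbf z$ are the variables $X_i/R^2$ of Lemma \ref{lem perimeter}(i), in an order independent of their values. So the conditional density of $\mathbf z$ is bounded by a fixed integrable function. By dominated convergence and Lemma \ref{lem twins},
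$$\lim_{M\to\infty}\ \limsup_{m\to\infty}\ \vp^{-(k-1)}\,\M_k\big(G(\vp)\cap\{\Pi_M<1/M\}\big)=0 .$$
We can therefore fix $M$ such that, for all large $m$,
\begin{equation}\label{eq twins lower}
\int_{G'}X_M\,d\M_k=\int_{G'}\Pi_M\,d\M_k\ge\frac{c_0}{4M}\,\vp^{k-1}.
\end{equation}

\noindent\emph{Step 3: the contradiction.} Let $\Sigma_\vp$ be the set of points of $\Sigma$ which are within distance $2\vp$ of another point of $\Sigma$. For each $y$, the set of $x\in B(y,\vp)$ such that $\mu(B(x,2\vp))\le M\vp^4$ has volume at most $M\vp^4$. By Step 1, integrating over $x$ first,
$$\int_{G'}X_M\,d\M_k\le\vp^{k-5}\,M\vp^4\int\#\Sigma_\vp\,d\overline\M .$$
Together with \eqref{eq twins lower}, this shows that $\int\#\Sigma_\vp\,d\overline\M\ge c_0/(4M^2)$ for all large $m$. But by Proposition \ref{prop finite}, the set $\Sigma$ is a.e.\@ finite and this integral tends to zero by dominated convergence. Hence there is no $k$-seed, and both theorems are proved.\qed

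\section{The geodesic networks}\label{sec networks}
By (G2) and (G3), every network is a finite planar directed graph. Its only source is $u$, its only sink is $v$, and all its directed paths are geodesics. We first show that it belongs to $\mathbb G$, and then we construct each element of $\mathbb G$.

\subsection{Forbidden configurations}
\begin{lemma}\label{lem degree}
Almost everywhere, all the inner vertices of all the networks have degree $3$.
\end{lemma}
\begin{proof}
By (G3), we have to exclude a vertex $o$ with two incoming edges $e_1,e_2$ and two outgoing edges $e_3,e_4$. The incoming edges belong to a cycle on which $D(u,\cdot)$ is maximal only at $o$, and the outgoing edges to a cycle on which it is minimal only at $o$. These cycles meet only at $o$, so they cannot cross. We may thus assume that the cyclic order is $e_1,e_2,e_3,e_4$.

By Lemma \ref{lem approx}, for an open set of triples $(x,a_1,a_2)$, the geodesic $\gamma_1$ follows $e_1$ and $e_3$ near $o$, and $\gamma_2$ follows $e_2$ and $e_3$. So it suffices to show that the following event is $\M_2$-null: some geodesic follows $\gamma_1$ down to the point $o$ where $\gamma_1$ and $\gamma_2$ merge, and leaves $\gamma_1$ at $o$ on the side opposite to $\gamma_2$.

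Let $\tau=\ell(o)$. By \cite{LG10}, $\tau$ is the minimum of $\ell_s$ between the times of $a_1$ and $a_2$. The branch of the Brownian tree from $a_1$ to $a_2$ gives a path on which $\ell\ge\tau$, with equality only at $o$. It avoids $o$, because $o$ has a unique geodesic to $x$. Hence $a_2\in O_R$ for some rational $R>\tau$.

Fix $R$ and condition on $\G_R$ and $a_2\in O_R$. The geodesics $\gamma_1,\gamma_2$ cut $H_R$ into two regions. Let $\mathcal S$ be the one which contains the slice of depth $R$, cut open along its sides. Then $R-\tau$ is the largest depth in the other region. By (H2), the conditional law of $\tau$ given $\mathcal S$ has no atoms.

Sample a dense sequence of points from the volume measure of $\mathcal S$. For such a point $z$ and a rational $t<R$, let $h(z,t)$ be the smallest height of a point of the side $\gamma_1$ which lies on a shortest path of $\mathcal S$ from $\gamma_1(t)$ to $z$. Almost surely, $\tau$ is none of these countably many numbers.

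On our event, however, take $t$ slightly larger than $\tau$, and take $z$ close to a point of $e_4$ near $o$. By Lemma \ref{lem approx}, every $D$-geodesic from $\gamma_1(t)$ to $z$ follows $\gamma_1$ until $o$ and then stays in the interior of $\mathcal S$. These paths are then the shortest paths of $\mathcal S$, so that $h(z,t)=\tau$. The event is therefore null.
\end{proof}

\begin{lemma}\label{lem forest}
Almost everywhere, no network has a cycle made of inner vertices.
\end{lemma}
\begin{proof}
On such a cycle, let $s_1,m_1,\dots,s_n,m_n$ be the successive local minima and maxima of $D(u,\cdot)$, and set $s_{n+1}=s_1$. The cycle consists of directed arcs from $s_j$ to $m_j$ and from $s_{j+1}$ to $m_j$. By (G2), $n\ge2$.

We extend these arcs slightly before each $s_j$ and after each $m_j$ in the network. By Lemma \ref{lem approx}, there are points $z_j,z'_j$ with rational coordinates, close to $s_j$ and $m_j$, such that the geodesics from $z_j$ to $z'_j$ and from $z_{j+1}$ to $z'_j$ contain the corresponding arcs. Adding up their lengths, we get
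$$\sum_{j=1}^n\big(D(z_j,z_j')-D(z_{j+1},z'_j)\big)=0 .$$
A small rational disc around an interior point of the first arc meets the geodesics from $z_1$ to $z_1'$ and none of the others. We conclude by Lemma \ref{lem generic} with $\Lambda=\{0\}$.
\end{proof}

\begin{lemma}\label{lem ends}
Almost everywhere, the ends of all the networks have degree at most $3$.
\end{lemma}
\begin{proof}
By Theorem \ref{th stars} and by symmetry, we only have to exclude that $u$ has degree $4$. In this case $v$ has degree at most $3$ by (G3). So there are geodesics $\eta_1,\dots,\eta_4$ from $u$ to $v$, starting with distinct edges, such that $\eta_1$ and $\eta_2$ are disjoint on $(0,h)$ and coincide after time $h$, for some $h<D(u,v)$.

Let $t$ be much smaller than $h$ and than the lengths of the edges. Choose points with rational coordinates: $b_i$ close to $\eta_i(2t)$ for $i\le4$, $z_i$ close to $\eta_i(t/2)$ for $i\le2$, and $z$ close to an interior point of $\eta_1$ after time $h$. By Lemma \ref{lem approx}, we can ensure that $u\in\Star(b)$ and that, for $i\le2$, the geodesics from $u$ or $z_i$ to $b_i$ contain $\eta_i(t)$, while those from $z_i$ to $z$ contain $\eta_i([t,h])$. Then
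$$D(u,b_i)=D(z_i,b_i)-D(z_i,z)+h+D(\eta_1(h),z)\qquad\text{for }i\le2,$$
so that
$$\Delta_b(u)=-D(z_1,z)+D(z_1,b_1)+D(z_2,z)-D(z_2,b_2).$$
Let $U$ be a small rational disc around $\eta_1(h/2)$. Among the geodesics corresponding to these four terms, only those from $z_1$ to $z$ meet $U$. Moreover $\Delta_b(u)$ belongs to
$$\Lambda=\big\{\Delta_b(y);\ y\in\Star(b),\ D(y,U)>\max_iD(y,b_i)\big\}.$$
This set is not affected by a change of the field in $U$, and it is null by Theorem \ref{th four}. We conclude by Lemma \ref{lem generic}.
\end{proof}

\subsection{Existence of the networks}
\begin{proof}[Proof of Theorem \ref{th networks}]
The first assertion follows from the three previous lemmas. By the transfer principle, it also holds for all the metrics $D_{\phi+f}$, $f\in\mathcal F$.

Let $G\in\mathbb G$ have at least two edges, the case of a single edge being clear. Let $U$ be a disc away from the insertions. Consider the following property of $U$: there exist $u,v\in U$ whose network is isomorphic to $G$ and such that
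\begin{equation}\label{eq shield}
D(u,v)<D(u,\partial U)+D(v,\partial U).
\end{equation}
It satisfies the assumptions of Lemma \ref{lem 01}. By the transfer principle, it is enough to find, for a.e.\@ $\phi$, a function $f\in\mathcal F$ such that $D_{\phi+f}$ has this property.

\medskip\noindent\emph{Step 1: wiring.} Choose a function $h$ on the vertices of $G$ which increases by at least $1$ along each edge, and give each edge this increment as its length. We call \emph{first} and \emph{last} edges those incident to the source and to the sink. If the source has degree $I\ge2$, we replace it by a cycle made of $I$ edges of length $1$ and bounding a face, so that each first edge $e$ starts from its own corner $p_e$. We do the same for the sink. We extend $h$ linearly on the edges of $G$, and as a constant on each of the two cycles.

We embed this graph in $U$, the two new faces being bounded, so that the middle of each edge $e$ of $G$ is a short interior segment of a $D$-geodesic. This segment is rigid. Its midpoint $g_e$ is declared a vertex and is called the gate of $e$. Let $D_n$ be given by Lemma \ref{lem wiring} with $F=S\setminus U$. The two cycles give Jordan curves in $K$, which bound closed discs $\mathsf F$ and $\mathsf F'$. When an end has degree $1$, the corresponding disc is replaced by the gate of its edge.

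In the graph, the length of a path from a gate or a corner to a gate equals the increment of $h$ if the path is directed. Otherwise it exceeds this increment by at least $1$. Hence, for $\rho$ small and $n$ large, Lemma \ref{lem wiring} gives the following facts.
\begin{itemize}
\item Every $D_n$-geodesic from $\mathsf F$ to $\mathsf F'$ goes through the gate of a first edge and then through the gate of a last edge, possibly the same one.
\item If there is a directed path from $g_e$ to $g_{e'}$, which is then unique, then the $D_n$-geodesics from $g_e$ to $g_{e'}$ stay close to it and follow the rigid segments near its gates.
\end{itemize}
Since the inner vertices form a forest, there are numbers $h_e$ such that $h_{e'}-h_e=D_n(g_e,g_{e'})$ whenever $e'$ follows $e$ at an inner vertex. They are defined up to one additive constant for each component of $G$ with its ends removed. We can take them as close as we wish to the $h(g_e)$. Then
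\begin{equation}\label{eq potential}
D_n(g_e,g_{e'})\ge h_{e'}-h_e,
\end{equation}
with equality if and only if there is a directed path from $g_e$ to $g_{e'}$.

For a first edge $e$, set $\Phi_e=D_n(\cdot,g_e)-h_e$. Let $\mathcal C$ be the countable set given by Lemma \ref{lem approx} for $D_n$. We choose the additive constants so that $\Phi_e\neq\Phi_{e'}$ at every point of $\mathcal C$ whenever $e$ and $e'$ lie in distinct components. We impose the same condition on the functions $D_n(\cdot,g_e)+h_e$ for the last edges.

\medskip\noindent\emph{Step 2: the endpoints.} We say that $u\in\mathsf F$ is \emph{balanced} if $\Phi_e(u)$ does not depend on the first edge $e$. At the corner $p_e$, the function $\Phi_e$ is strictly the smallest. On the side between two corners, the minimum is reached only by the functions of these corners. If $I=3$, the Knaster--Kuratowski--Mazurkiewicz lemma, applied to the closed sets $\{\Phi_e=\min_{e'}\Phi_{e'}\}$, gives a balanced point. If $I=2$, the balanced points disconnect $\mathsf F$, so there are uncountably many of them. Balanced points of $\mathsf F'$ are defined and obtained in the same way.

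Let $u$ and $v$ be balanced. By \eqref{eq potential}, the $D_n$-geodesics from $u$ to $v$ are exactly the concatenations of geodesics through the successive gates of a directed path of $G$ from the source to the sink. By the facts above and (G2), the part of the network between the first and the last gates is isomorphic to the corresponding part of $G$. The union $\mathcal A_u$ of the geodesics from $u$ to the first gates meets the rest of the network only at these gates, since otherwise a geodesic from $u$ to $v$ would visit the gates in an order which is not allowed. It remains to choose $u$ so that $\mathcal A_u$ consists of $I$ paths, disjoint apart from $u$. The choice of $v$ is symmetric.

We claim that no point $z\ne u$ of $\mathcal A_u$ has two outgoing edges. If they led to gates in the same component, there would be a cycle of inner vertices. If they led to gates $g_e,g_{e'}$ in distinct components, then $\Phi_e=\Phi_{e'}$ would hold on a geodesic from $u$ to $z$, hence at a point of $\mathcal C$. This proves the claim. So $\mathcal A_u$ has the desired form as soon as $u$ has degree $I$. This holds when $I=3$ by Lemma \ref{lem ends}, and when $I=1$ since $u$ is then a gate.

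When $I=2$, we show that only countably many balanced points have degree $3$. To each of them we associate three points of $\mathcal C$, one in the interior of each of its edges in $\mathcal A_u$. Assume that three balanced points have the same triple $(z_1,z_2,z_3)$. The nine paths from these points to the $z_i$'s are initial parts of geodesics to $v$. By the claim, none of them goes through another of the three balanced points, and two paths leading to distinct $z_i$'s can meet only at a common origin. This gives a $K_{3,3}$ minor in the sphere, which is impossible. So we can choose a balanced point of degree $2$.

Finally, as $n\to\infty$, the $D_n$-distance from $\partial\mathsf F\cup\partial\mathsf F'$ to $\partial U$ tends to infinity, while the $D_n$-diameter of $\partial\mathsf F\cup\partial\mathsf F'$ stays bounded. Thus \eqref{eq shield} holds for $n$ large, and the proof is complete.
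\end{proof}

\section{Conjectures}\label{sec conj}
Theorem \ref{th networks} does not give the sizes of the exceptional sets. For $G\in\mathbb G$, let $I$ and $I'$ be the degrees of the two ends, and let $c(G)$ be the number of components of $G$ with its ends removed.
\begin{conjecture}
Almost surely, for every $G\in\mathbb G$, the set of pairs $(u,v)$ whose network is isomorphic to $G$ has Hausdorff dimension $11-2I-2I'+c(G)$.
\end{conjecture}
The upper bound follows from \cite{MQ}, and the case of normal networks from \cite{AKM17}. Note that the formula gives zero for $I=4$ and $I'=c(G)=3$. This is the critical network which is excluded here by Theorem \ref{th four}.

\end{document}
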